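\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\RMD}{\textsc{RM-Dec}}

\title{Finding the Nearest Reed--Muller Codeword is Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider maximum-likelihood decoding of binary Reed--Muller codes. The input is the full truth table of a Boolean function of $m$ variables, and the task is to find a closest polynomial of degree at most $r$. We prove that the decision version is NP-complete under deterministic many-one reductions. This holds for every fixed ratio $r/m\in(0,1)$, including the codes of rate $1/2$, and even for radii at most $\delta^{1+\epsilon}$, where $\delta$ is the minimum distance.

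We also determine the complexity of small orders. Under the Satisfiability Hypothesis, no fixed order $r\ge2$ can be decoded in time $2^{O(m^{r-\epsilon})}$, so trying all $2^{O(m^r)}$ codewords is essentially optimal. Under the randomized hypothesis, exhaustive search remains essentially optimal for growing orders $r=o(m)$. Second-order codes have no polynomial-time decoder unless $\mathrm{FPT}=\mathrm{W}[1]$. Our starting point is an idea from a lower bound for crossword puzzles: a formula of size $N$ can be written in a square of side $O(\sqrt N)$ so that each constraint lies in one row or one column.
\end{abstract}

\section{Introduction}

Reed--Muller codes date from 1954 and are among the most studied error-correcting codes \cite{ASY,MS}. The code $\RM(r,m)$, of \emph{order} $r$, consists of the truth tables of the $m$-variate polynomials of degree at most $r$ over $\F$. Its length is $n=2^m$. These codes achieve the capacity of symmetric channels \cite{AS}, provided that the receiver can find the most likely codeword. On the binary symmetric channel, that is a codeword nearest to the received word. The same task arises in cryptography, where the distance to $\RM(r,m)$ is called the $r$-th order nonlinearity, and in the optimization of quantum circuits \cite{AM}. This article asks whether it can be done in time polynomial in $n$.

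Several special cases are tractable. Majority logic corrects any number of errors below half the minimum distance \cite{MS}, and for fixed $r$ list decoding almost reaches the minimum distance \cite{GKZ}. For arbitrary received words, the fast Hadamard transform handles $r=1$, the orders $r\ge m-2$ are elementary, and Seroussi and Lempel \cite{SL} solved $r=m-3$.

On the negative side, Berlekamp, McEliece and van Tilborg \cite{BMT} proved that decoding general linear codes is NP-complete. Bruck and Naor \cite{BN} proved it for a fixed sequence of codes built for that purpose. Guruswami and Vardy \cite{GV} obtained hardness for Reed--Solomon codes over exponentially large fields, with evaluation points chosen by the reduction (see also \cite{GGG}). They left open the problem of finding such a result for a natural family of binary codes. The closest earlier work to ours is by Gopalan, Khot and Saket \cite{GKS}, who showed that it is NP-hard, even approximately, to fit a low-degree polynomial to values given on a \emph{list of points} of $\F^m$. Their lists have length polynomial in $m$. Such a result, like any hardness result in which the input is a syndrome of length $m^{O(1)}$, is compatible with a decoder that runs in time $2^{O(m)}=n^{O(1)}$. We know of no earlier worst-case hardness result that excludes such a decoder for Reed--Muller codes. The difficulty is that a reduction has no freedom to choose the code, may use only logarithmically many variables, and must account for every point of the cube.

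\paragraph*{Our Results}
We build on an idea of Gourv\`es, Harutyunyan, Lampis and Melissinos \cite{GHLM}, who encode a formula of size $N$ in a crossword with $O(\sqrt N)$ slots. They assign variables to rows and clauses to columns so that no cell has to carry two variables. Every constraint can then be checked inside one row or one column. (A related coloring argument appears in \cite{ALSZ}.) We observe that the coefficient table of a bilinear form is such a grid, and that a single evaluation of the form reads the parity of any set of cells in one row or one column. A form of degree $r$ gives an $r$-dimensional grid, and so an instance of size $N$ fits in $O(rN^{1/r})$ variables.

In Section~\ref{sec:small} we turn this observation into lower bounds. For each fixed $r\ge 2$, the Satisfiability Hypothesis excludes time $2^{O(m^{r-\epsilon})}$ (Theorem~\ref{thm:fixed}). For $r=o(m)$, its randomized version excludes time $2^{O(K^{1-\epsilon})}$, where $K$ is the dimension of the code (Theorem~\ref{thm:growing}). Both bounds match exhaustive search up to the $\epsilon$. We also show that a polynomial-time decoder for $\RM(2,m)$ would imply $\mathrm{FPT}=\mathrm{W}[1]$ (Theorem~\ref{thm:clique}), and that the quasi-polynomial dependence on the error in the quadratic Goldreich--Levin algorithm of \cite{BC} is essentially necessary (Corollary~\ref{cor:gl}).

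A grid of constant side and logarithmic dimension already gives NP-hardness under randomized reductions. In Section~\ref{sec:linear} we remove the randomness with a second construction and obtain our main result: decoding is NP-complete whenever $r/m$ stays bounded away from $0$ and $1$ (Theorem~\ref{thm:main}).

\section{Problem Statement and Preliminaries}

A \emph{word} is a function $f:\F^m\to\F$. We identify it with its support and write $|f|$ for its weight. We write $\one_S$ for the indicator of a set $S$, and call an affine subspace a \emph{flat}. The dimension of $\RM(r,m)$ is $K(r,m)=\sum_{i\le r}\binom mi$. Let
\[
\dist_r(f)=\min\{|f+p| : p\in\RM(r,m)\}.
\]
In \textsc{Reed--Muller Decoding} (\RMD{} for short) we are given $r$, the $2^m$ values of a word $f$, and an integer $\tau$, and we ask whether $\dist_r(f)\le\tau$. The problem is in NP, since a codeword is a certificate.

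We use three standard facts; see \cite[Chap.~13]{MS} for the first two.
\begin{enumerate}
\item[(F1)] The minimum distance of $\RM(r,m)$ is $\delta=2^{m-r}$. The indicator of every flat of dimension $m-r$ is a codeword.
\item[(F2)] The dual of $\RM(r,m)$ is $\RM(m-r-1,m)$. In particular, the words of degree at most $m-1$ are those of even weight.
\item[(F3)] Suppose that $X\subseteq\F^m$ has fewer than $2^{j+1}$ points, or lies in a Hamming ball of radius $j$. Then every function on $X$ is the restriction of a polynomial of degree at most $j$.
\end{enumerate}
The first case of (F3) holds because, by (F1) and (F2), no nonzero word of the dual of $\RM(j,m)$ is supported in $X$. For the second, move the center of the ball to $0$ and note that the matrix of monomials of degree at most $j$ against points of weight at most $j$ is unitriangular.

Our first observation is that increasing $r$ or $m-r$ cannot make the problem easier.

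\begin{proposition}\label{prop:pad}
Let $f$ be a word and $z$ a new variable. Put $f'(x,z)=f(x)$ and $f''(x,z)=zf(x)$. Then $\dist_r(f')=2\,\dist_r(f)$ and $\dist_{r+1}(f'')=\dist_r(f)$.
\end{proposition}

\begin{proof}
For $f'$, each of the halves $z=0$ and $z=1$ costs at least $\dist_r(f)$, and a polynomial that ignores $z$ attains this on both. For $f''$, write a polynomial of degree at most $r+1$ as $p_0(x)+zp_1(x)$ with $\deg p_1\le r$. Its distance from $f''$ is $|p_0|+|p_0+p_1+f|\ge|p_1+f|$, with equality when $p_0=0$.
\end{proof}

The crossword bound of \cite{GHLM} assumes the randomized Exponential Time Hypothesis. A recent preprint reports a subexponential algorithm for \textsc{3-SAT} \cite{OAI}, so we rely on the weaker hypothesis of Stearns and Hunt \cite{SH}, which that algorithm does not contradict. See \cite{MIT} for its equivalent forms.

\begin{conjecture}[Satisfiability Hypothesis, SH]
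For no $\epsilon>0$ can \textsc{3-SAT} on formulas with $\mu$ clauses be solved in time $2^{O(\mu^{1-\epsilon})}$.
\end{conjecture}

The \emph{randomized SH} says the same of bounded-error randomized algorithms.

Most of our reductions start from the following problem. A \emph{signed graph} is a graph $G=(V,E)$ with a sign $\sigma_e\in\F$ on each edge. A labeling $\lambda:V\to\F$ \emph{violates} the edge $e=uv$ if $\lambda(u)+\lambda(v)\ne\sigma_e$. Let $\opt(G)$ be the least number of edges violated by a labeling. The next statement is a version of the classical reduction to \textsc{Max-Cut}.

\begin{proposition}\label{prop:signed}
From a \textsc{3-SAT} formula with $\mu$ clauses we can compute, in polynomial time, a simple $4$-regular signed graph $G$ with $N=O(\mu)$ vertices and an integer $k\le 2N$ such that the formula is satisfiable if and only if $\opt(G)\le k$.
\end{proposition}

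\begin{proof}
By the usual padding, assume that each clause has three distinct variables. Take one new variable $z$, and a new variable $w$ for each clause. Replace the clause $a\lor b\lor c$ by three copies of each of the triples $(a,b,w)$ and $(\neg w,c,z)$. The formula is satisfiable if and only if some assignment makes no triple constant. Indeed, by complementing we may take $z=0$, and then a suitable $w$ exists exactly when the clause is true.

Create a vertex for each occurrence of a literal. Join the vertices of each triple in a triangle with all signs $1$. Each variable has at least three occurrences, all in different triples. Join them in a cycle, with sign $0$ between equal literals and sign $1$ between opposite ones. The graph is simple and $4$-regular. A triangle has three violated edges if its labels are equal, and one otherwise. So we let $k$ be the number of triangles.
\end{proof}

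\section{When the Order is Small}\label{sec:small}

In this section we show that codes of small order $r\ge2$ cannot be decoded much faster than by trying every codeword.

\paragraph*{Overview}
The proof has two steps. We first draw a signed graph in an $r$-dimensional grid so that each edge lies on an axis-parallel line. This expresses $\opt(G)$ through the values of an unknown multilinear form at a few points. We then show that a truth table can simulate arbitrary weights on the points, including weight zero. The two steps meet at the following problem.

\begin{definition}
In \textsc{Multilinear Fit} we are given $m_0$ variables split into $r$ nonempty blocks, integers $h\ge1$ and $\theta$, and weights $W:\F^{m_0}\to\mathbb Z$ with $\sum_x|W(x)|<2^h$. The \emph{score} of a polynomial $P$ is $\sum_xW(x)(-1)^{P(x)}$. We ask whether some \emph{$r$-linear form}, that is, some polynomial that is linear in each block, has score at least $\theta$.
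\end{definition}

\subsection{Writing a Graph in a Grid}

The next lemma is a deterministic, $r$-dimensional counterpart of the partition in \cite{GHLM}. Sending each edge through an intermediate cell is the routing idea of Valiant and Brebner \cite{VB}.

\begin{lemma}\label{lem:grid}
Let $r,q\ge2$, and let $G$ be a simple $4$-regular graph with at most $q^r$ vertices. In time $2^{O(rq)}$ we can find a subdivision $G'$ of $G$, with each edge replaced by a path of at most $2r$ edges, such that
\begin{itemize}
\item the vertices of $G'$ are distinct cells of $\Sigma^r$, where $|\Sigma|=11q$, and
\item adjacent vertices of $G'$ differ in exactly one coordinate.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the disjoint union of $\Sigma_0$ and $\Sigma_1$, of sizes $q$ and $10q$. Identify the vertices of $G$ with distinct cells of $\Sigma_0^r$. We will give each edge $e$ a name $w^e\in\Sigma_1^r$. For an endpoint $u$ of $e$ and $0\le j\le r$, put
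\[
c(u,e,j)=(w^e_1,\dots,w^e_j,u_{j+1},\dots,u_r).
\]
We want $c(u,e,j)\ne c(u',e',j)$ whenever $e\ne e'$ and $j\ge1$.

Choose the names one edge at a time. Fix an endpoint $u$ of the current edge and $j\ge1$. At most $q^j$ vertices $u'$ agree with $u$ after position $j$, and each has four edges. So at most $4q^j$ of the $(10q)^j$ prefixes of length $j$ are forbidden. Summing over both endpoints and all $j$, the fraction of forbidden names is at most $8\sum_{j\ge1}10^{-j}<1$. We find an allowed name by exhaustive search.

For $e=uv$, let $j$ be least with $c(u,e,j)=c(v,e,j)$. Then $1\le j\le r$. Replace $e$ by the path
\[
u=c(u,e,0),\ c(u,e,1),\ \dots,\ c(u,e,j)=c(v,e,j),\ \dots,\ c(v,e,1),\ c(v,e,0)=v .
\]
Cells with different third arguments contain different numbers of symbols of $\Sigma_1$. Together with the choice of $j$ and of the names, this shows that these are internally disjoint paths whose inner cells avoid $\Sigma_0^r$.
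\end{proof}

\begin{lemma}\label{lem:fit}
Let $r,q\ge2$, and let $G$ be a simple $4$-regular signed graph with at most $q^r$ vertices. In time $2^{O(rq)}$, the question whether $\opt(G)\le k$ reduces to \textsc{Multilinear Fit} with $r$ blocks, $m_0=11rq$ and $h=2rq$.
\end{lemma}

\begin{proof}
Take $G'$ from Lemma~\ref{lem:grid}. On the path replacing $e$, give one edge the sign $\sigma_e$ and the others the sign $0$. Once the labels of its ends are fixed, the best labeling of the path violates one edge if $e$ is violated, and none otherwise. Thus $\opt(G')=\opt(G)$.

Each block is a copy of $\F^\Sigma$, with standard basis $(\mathbf e_a)_{a\in\Sigma}$. The $r$-linear forms $P$ correspond bijectively to the labelings $\lambda:\Sigma^r\to\F$, through $\lambda(c)=P(\mathbf e_{c_1},\dots,\mathbf e_{c_r})$. To an edge $cc'$ of $G'$ whose ends differ in coordinate $i$ we associate the point
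\[
x_{cc'}=(\mathbf e_{c_1},\dots,\mathbf e_{c_i}+\mathbf e_{c'_i},\dots,\mathbf e_{c_r}).
\]
Distinct edges get distinct points, and $P(x_{cc'})=\lambda(c)+\lambda(c')$. Set $W(x_{cc'})=(-1)^{\sigma_{cc'}}$, and $W=0$ elsewhere. The score of $P$ is $|E(G')|$ minus twice the number of violated edges, so we take $\theta=|E(G')|-2k$. Finally, $\sum_x|W(x)|\le4rq^r<2^{2rq}$.
\end{proof}

\subsection{Removing the Weights}

Call a map $\gamma:\F^t\to\F^\kappa$ \emph{good for $r$} if
\[
\bigl|\E_z(-1)^{a\cdot\gamma(z)+p(z)}\bigr|\le2^{-\kappa}
\qquad\text{for all nonzero }a\in\F^\kappa\text{ and all }p\in\RM(r,t).
\]
Both parts of the next lemma are standard. The first is the Cauchy--Schwarz argument of Babai, Nisan and Szegedy \cite{BNS}.

\begin{lemma}\label{lem:good}
Let $\kappa\ge r\ge2$.
\begin{enumerate}
\item[(i)] For $t=(r+1)(2^{r+1}\kappa+r)$, a good map can be computed in time $2^{O(t)}$.
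\item[(ii)] For $t=10\kappa$, a uniformly random map is good with probability at least $0.99$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $L=2^{r+1}\kappa+r$ and view $z$ as a tuple $(z_0,\dots,z_r)$ of elements of the field $\mathbb F_{2^L}$. Let $\gamma(z)$ be the first $\kappa$ coordinates of the product $z_0\cdots z_r$, in some basis over $\F$. For $a\neq0$, the function $T=a\cdot\gamma$ is a nonzero linear functional of this product. Applying Cauchy--Schwarz once for each $z_i$ gives
\[
\bigl|\E_z(-1)^{(T+p)(z)}\bigr|^{2^{r+1}}
\le\E_{z^0,z^1}\prod_{\omega\in\{0,1\}^{r+1}}(-1)^{(T+p)(z_0^{\omega_0},\dots,z_r^{\omega_r})}.
\]
Each monomial of $p$ misses one of the $r+1$ blocks, so it cancels in the product. By multilinearity, the right side equals $\E_u(-1)^{T(u)}$ for uniform $u=z^0+z^1$. The average over $u_0$ is zero unless $u_1\cdots u_r=0$, which has probability at most $r2^{-L}\le2^{-2^{r+1}\kappa}$.

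(ii) For fixed $a\ne0$ and $p$, Hoeffding's inequality bounds the probability of failure by $2\exp(-2^{t-2\kappa-1})=2\exp(-2^{8\kappa-1})$. Since $r\le t/10$ and the binary entropy of $1/10$ is below $1/2$, we have $K(r,t)\le2^{5\kappa}$. A union bound over at most $2^\kappa\cdot2^{2^{5\kappa}}$ pairs $(a,p)$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:weights}
Let $\kappa=m_0+2h+5$. Given a map $\gamma:\F^t\to\F^\kappa$ that is good for $r$, an instance of \textsc{Multilinear Fit} reduces in time $2^{O(\kappa+t)}$ to \RMD{} with order $r$ and $m=m_0+t$ variables.
\end{lemma}

\begin{proof}
We first pass from $r$-linear forms to all polynomials of degree at most $r$. Call $x\in\F^{m_0}$ \emph{pinned} if one of its blocks is zero, and let $\pi$ be the number of pinned points. A polynomial vanishes on all pinned points exactly when each of its monomials meets every block. For degree at most $r$, this means that it is an $r$-linear form.

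Let $W'$ be $W$ with $2^h$ added at every pinned point. A polynomial that is nonzero at a pinned point loses at least $2^{h+1}>2\sum_x|W(x)|$ of the added score, so under $W'$ it does worse than every $r$-linear form. Hence the best $W'$-score over $\RM(r,m_0)$ is $\Omega+2^h\pi$, where $\Omega$ is the best $W$-score of an $r$-linear form. Note that $|W'(x)|<2^{h+1}$.

For each $x$ choose $S_x\subseteq\F^{h+2}$ with $|S_x|=2^{h+1}-W'(x)$. The mean of $(-1)^{\one_{S_x}}$ is then $2^{-h-1}W'(x)$. Let $\gamma'$ consist of the first $h+2$ outputs of $\gamma$, and define
\[
f(x,z)=\one_{S_x}(\gamma'(z)).
\]
For $P\in\RM(r,m)$ put
\[
\Phi(P)=2^{h+1}\sum_x\E_z(-1)^{f(x,z)+P(x,z)}=2^{h+1-t}\bigl(2^m-2|f+P|\bigr).
\]
Expand each $(-1)^{\one_{S_x}}$ in the characters of $\F^{h+2}$. The trivial characters contribute
\[
\E_z\sum_xW'(x)(-1)^{P(x,z)} .
\]
Every $P(\cdot,z)$ has degree at most $r$, so this is at most $\Omega+2^h\pi$, with equality for a suitable $P$ that ignores $z$. All Fourier coefficients have absolute value at most $1$, and every $P(x,\cdot)$ has degree at most $r$. As $\gamma$ is good, the other characters contribute at most $2^{h+1}\cdot2^{m_0}\cdot2^{h+2}\cdot2^{-\kappa}=1/4$ in absolute value.

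Thus $\max_P\Phi(P)$ is within $1/4$ of the integer $\Omega+2^h\pi$. It follows that $\Omega\ge\theta$ if and only if
\[
\dist_r(f)\le\Bigl\lfloor2^{m-1}-2^{t-h-2}\bigl(\theta+2^h\pi-\tfrac12\bigr)\Bigr\rfloor. \qedhere
\]
\end{proof}

\subsection{Lower Bounds}

We can now put the two steps together.

\begin{theorem}\label{thm:fixed}
Assume SH. For every fixed $r\ge2$ and $\epsilon>0$, \RMD{} with order $r$ cannot be solved in time $2^{O(m^{r-\epsilon})}$.
\end{theorem}

\begin{proof}
From a formula with $\mu$ clauses, build the graph of Proposition~\ref{prop:signed}, and let $q=\lceil N^{1/r}\rceil$. Lemmas~\ref{lem:fit}, \ref{lem:good}(i) and~\ref{lem:weights} give an equivalent instance of order $r$ with $m=O(q)=O(\mu^{1/r})$, where the constants depend on $r$. This takes time $2^{O(m)}\le2^{O(\sqrt\mu)}$. The supposed algorithm would solve that instance in time $2^{O(\mu^{1-\epsilon/r})}$.
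\end{proof}

With a random map the constants no longer depend on $r$, and we may let the order grow.

\begin{theorem}\label{thm:growing}
Assume the randomized SH. Let $r(m)=o(m)$ be computable in time polynomial in $m$, with $r(m)\ge2$ and $r(m+1)-r(m)\in\{0,1\}$. For every $\epsilon>0$, \RMD{} with order $r(m)$ cannot be solved in time $2^{O(K^{1-\epsilon})}$, where $K=K(r(m),m)$, even by a randomized algorithm.
\end{theorem}

\begin{proof}
For the instances of Lemma~\ref{lem:fit} we have $\kappa=15rq+5$. So Lemmas~\ref{lem:good}(ii) and~\ref{lem:weights} turn a graph with at most $q^r$ vertices into an instance with $11rq+10\kappa\le200rq$ variables, which is equivalent to it with probability at least $0.99$.

Write $q(m)=\lfloor m/(200r(m))\rfloor$, $C_m=q(m)^{r(m)}$ and $K_m=K(r(m),m)$. Since $q(m)\to\infty$,
\[
K_m\le\bigl(em/r(m)\bigr)^{r(m)}=C_m^{1+o(1)}.
\]
Moreover, $K_{m+1}\le K_m^{1+o(1)}$. Indeed, if $r$ is eventually constant, then eventually $K_{m+1}\le2K_m$. Otherwise $K_m=m^{\omega(1)}$, and $K_{m+1}\le(m+2)K_m$ always holds.

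Given a graph from Proposition~\ref{prop:signed} with $N$ large, take the least $m$ with $C_m\ge N$. Then $C_{m-1}<N$, so $K_m\le N^{1+o(1)}$. Since $K_m\ge m^2/2$, we also get $m\le N^{1/2+o(1)}$. Run the reduction with $r(m)$ and $q(m)$, and pad to exactly $m$ variables by Proposition~\ref{prop:pad}. The reduction and the supposed algorithm together take time $2^{N^{1/2+o(1)}}+2^{N^{1-\epsilon+o(1)}}$, contrary to the randomized SH.
\end{proof}

The \emph{correlation} of $f$ with $p$ is $\E_x(-1)^{f(x)+p(x)}$. Given query access to $f$, Bri\"et and Castro-Silva \cite{BC} find a quadratic polynomial whose correlation with $f$ is within $\eta$ of the maximum, in randomized time $m^{O(1)}2^{O(\log^2(1/\eta))}$. The square in this bound cannot be lowered.

\begin{corollary}\label{cor:gl}
Under the randomized SH, for no $\epsilon>0$ can this task be done in time $m^{O(1)}2^{O(\log^{2-\epsilon}(1/\eta))}$.
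\end{corollary}

\begin{proof}
Distinct correlations differ by at least $2^{1-m}$, so with $\eta=2^{-m}$ the output is a nearest codeword. Apply Theorem~\ref{thm:growing} with $r=2$.
\end{proof}

Weights can also require a line of the grid to belong to an arbitrary dictionary, as in a real crossword. This yields a lower bound that does not depend on SH.

\begin{theorem}\label{thm:clique}
Deciding whether a graph with $N$ vertices has a clique of size $k$ reduces, in time $2^{O(k)}N^{O(1)}$, to \RMD{} with order $2$ and $m=O(k+\log N)$. Hence no fixed order $r\ge2$ can be decoded in time $n^{O(1)}$ unless $\mathrm{FPT}=\mathrm{W}[1]$.
\end{theorem}

\begin{proof}
View the vertex set $V$ as a subset of $\F^L$, where $L=\lceil\log_2N\rceil$. We use two blocks, $x\in\F^{2k}$ and $y\in\F^{2L}$, so the bilinear forms are the functions $y\cdot Mx$ for matrices $M$. Let $\mathbf e_1,\dots,\mathbf e_k,\mathbf e'_1,\dots,\mathbf e'_k$ be a basis of $\F^{2k}$. We give $k^2+2k$ vectors $x$ a dictionary $D_x\subseteq\F^{2L}$:
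\begin{align*}
D_{\mathbf e_i}&=V\times\{0\}, & D_{\mathbf e_i+\mathbf e'_i}&=\{(v,v):v\in V\},\\
D_{\mathbf e'_i}&=\{0\}\times V, & D_{\mathbf e_i+\mathbf e'_j}&=\{(u,v):uv\text{ is an edge}\}\quad(i\ne j).
\end{align*}
All the conditions $Mx\in D_x$ hold exactly when $M\mathbf e_i=(v_i,0)$ and $M\mathbf e'_i=(0,v_i)$ for a clique $v_1,\dots,v_k$.

For these $x$ set $W(x,y)=\sum_{a\in D_x}(-1)^{a\cdot y}$, and set $W=0$ elsewhere. By orthogonality of characters, the score of $y\cdot Mx$ is $2^{2L}$ times the number of conditions that hold. We take $\theta=2^{2L}(k^2+2k)$. Since $\sum|W|\le(k^2+2k)2^{4L}$, both $m_0$ and $h$ are $O(k+L)$. Lemmas~\ref{lem:good}(i) and~\ref{lem:weights} complete the reduction, and Proposition~\ref{prop:pad} extends it to larger fixed orders.
\end{proof}

\section{When the Order is Linear in the Number of Variables}\label{sec:linear}

With $q=2$ and $r=\lceil\log_2N\rceil$, the reduction in the proof of Theorem~\ref{thm:growing} uses $O(\log N)$ variables and runs in polynomial time. So \RMD{} is NP-hard under randomized reductions. We cannot use Lemma~\ref{lem:good}(i) here, because it needs more than $2^r$ variables. In this section we avoid good maps altogether.

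\begin{theorem}\label{thm:main}
Fix $\epsilon>0$, and let $r(m)$ be computable in time polynomial in $m$, with $\epsilon m\le r(m)\le(1-\epsilon)m$ for all large $m$. Then \RMD{} with order $r(m)$ is NP-complete under deterministic many-one reductions. This remains true for instances with $\tau\le\delta^{1+\epsilon}$, where $\delta=2^{m-r(m)}$.
\end{theorem}

\paragraph*{Overview}
We again place the vertices in a grid of constant side and logarithmic dimension, with one variable for each symbol in each coordinate. This time the cell of a vertex $v$ determines a flat $A_v$ whose indicator is a codeword of minimum weight. Two such flats share one point if their vertices are adjacent, and are disjoint otherwise. The received word contains exactly half of the unshared points of each flat. Adding $\one_{A_v}$ to it therefore changes the weight only at the shared points, where it has the effect of flipping the label of $v$. The main work is to show that no other codeword does better.

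For this we bound the weight of a word by the rank of its matrix of moments. Arguments of this kind go back to Seroussi and Lempel \cite{SL} and Smolensky \cite{Smo}, and are used for decoding random errors in \cite{SSV,KP}. The cells form a Nisan--Wigderson design \cite{NW}. Representing combinatorial objects by flats inside a truth table also appears in the work of Hirahara, Oliveira and Santhanam \cite{HOS} on circuit minimization.

\paragraph*{Construction}
Let $G=(V,E)$ be a simple $4$-regular signed graph with $N$ vertices and $2N$ edges. Put
\[
b=5\lceil\log_2(2N)\rceil+1,\quad s=2b+3,\quad \ell=4b+4,\quad m=b+260\ell,\quad r=m-2s-1 .
\]
By (F2), the codewords of $\RM(r,m)$ are the words orthogonal to all polynomials of degree at most $2s$. We write a point of $\F^m$ as $(a,z)$. Here $a\in\F^b$ is its \emph{address}, and the coordinates of $z$ are indexed by $[\ell]\times[260]$, where $[j]=\{1,\dots,j\}$.

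\emph{Addresses.} Choose $p_e\in\F^b$ for $e\in E$ one at a time, each different from every sum of at most five earlier ones, including the empty sum. This is possible because $(2N)^5<2^b$. Distinct sets of at most three edges then have distinct sums. Let $F_v$ be the affine hull of the four points $p_e$ with $e\ni v$. It consists of these points and their four sums of three, so it has dimension $3$. As $G$ is simple, $F_u\cap F_v=\{p_e\}$ if $e=uv$ is an edge, and $F_u\cap F_v=\emptyset$ for all other pairs $u\ne v$. In particular, an address lies in at most two of the $F_v$.

\emph{Cells.} Give each vertex a cell $\nu_v\in[260]^\ell$ so that adjacent vertices agree in no coordinate and any two vertices agree in at most $b$ coordinates. This can also be done one vertex at a time. Suppose that each coordinate of the next cell is drawn independently and uniformly from the at least $256$ symbols not used there by a neighbor. The probability of agreeing with a given earlier cell in $b+1$ or more coordinates is at most $2^\ell\,256^{-(b+1)}=2^{-\ell}<1/N$. So a valid cell exists, and we find it by exhaustive search.

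\emph{Flats.} Let $T_v=\{(i,\nu_v(i)):i\in[\ell]\}$, and define
\[
A_v=\{(a,z): a\in F_v,\ \mathrm{supp}(z)\subseteq T_v\},\qquad U=\bigcup_{v\in V}A_v .
\]
The flat $A_v$ has dimension $3+\ell=2s+1$, so $\one_{A_v}\in\RM(r,m)$ by (F1). If $e=uv$ is an edge, then $T_u\cap T_v=\emptyset$ and $A_u\cap A_v=\{(p_e,0)\}$. All other pairs of flats are disjoint. Thus $A_v$ has four shared points and $2^{2s+1}-4$ unshared ones.

Fix affine functions $\alpha_1,\alpha_2,\alpha_3$ of the address, depending on $v$, that are coordinates on $F_v$. Together with the $z_i$ for $i\in T_v$, they identify $A_v$ with $\F^{2s+1}$. Degrees of functions on $A_v$ refer to these coordinates.

\emph{The received word.} Exactly $2^{2s}$ points of $A_v$ have at least $s+1$ of these coordinates equal to $1$. They form a Hamming ball of radius $s$. None of them has $z=0$, because $s\ge3$, so all are unshared. Let $H_v$ be this ball with any two points removed. Then $H_v$ contains exactly half of the unshared points of $A_v$. We set
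\[
H=\bigcup_{v\in V}H_v,\qquad y=H\cup\{(p_e,0):\sigma_e=1\}.
\]

This completes the construction. It takes polynomial time, since $m=O(\log N)$. For a labeling $\lambda$, consider the codeword $c_\lambda=\sum_v\lambda(v)\one_{A_v}$. The word $y+c_\lambda$ contains half of the unshared points of each flat, and for $e=uv$ its value at $(p_e,0)$ is $\sigma_e+\lambda(u)+\lambda(v)$. Therefore
\begin{equation}\label{eq:cost}
|y+c_\lambda|=N(2^{2s}-2)+\#\{\text{edges violated by }\lambda\}.
\end{equation}

It remains to prove that every codeword nearest to $y$ has the form $c_\lambda$. We need two interpolation lemmas, one for points inside $U$ and one for points outside.

\begin{lemma}\label{lem:inside}
Let $D\ge s$, and let $g$ be a function on $A_v$ of degree at most $D$ that vanishes on $F_v\times\{0\}$. Then some polynomial on $\F^m$ of degree at most $D$ equals $g$ on $A_v$ and vanishes on every $A_u$ with $u\ne v$.
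\end{lemma}

\begin{proof}
Since $g$ vanishes at $z=0$, it is a sum of monomials $\alpha^Jz^I$ of degree at most $D$ with $J\subseteq[3]$ and $\emptyset\ne I\subseteq T_v$. It suffices to treat one such monomial.

If $|I|>b$, then $I\not\subseteq T_u$ for all $u\ne v$. So the monomial itself vanishes on every other $A_u$.

If $|I|\le b$, take $\one_{F_v}(a)\,\alpha^Jz^I$. Every function of the address has degree at most $b$, so this polynomial has degree at most $2b\le D$. It agrees with the monomial on $A_v$. If $u\neq v$ is not adjacent to $v$, its first factor vanishes on $A_u$. If $u$ is adjacent to $v$, then $T_u\cap T_v=\emptyset$, and so $z^I$ vanishes on $A_u$.
\end{proof}

Let $\cP$ be the space of polynomials on $\F^m$ of degree at most $s$, and let $\cP_0$ be the subspace of those that vanish on $U$. We write $\cP|_X$ and $\cP_0|_X$ for the spaces of their restrictions to a set $X$.

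\begin{lemma}\label{lem:outside}
If $X\subseteq\F^m\setminus U$ and $|X|\le20N+1$, then $\cP_0|_X=\F^X$.
\end{lemma}

\begin{proof}
Let $\xi=(a^*,z^*)\in X$. There are at most two vertices $v$ with $a^*\in F_v$. For each of them $\xi\notin A_v$, so there is an index $i_v\in\mathrm{supp}(z^*)\setminus T_v$. The polynomial
\[
\one_{\{a^*\}}(a)\prod_{v:\,a^*\in F_v}z_{i_v}
\]
has degree at most $b+2$, equals $1$ at $\xi$, and vanishes on $U$. Since $20N+1<2^{b+1}$, (F3) gives a polynomial of degree at most $b$ that equals $\one_{\{\xi\}}$ on $X$. The product of the two has degree at most $2b+2\le s$. It lies in $\cP_0$ and equals $\one_{\{\xi\}}$ on $X$.
\end{proof}

We now come to the rank argument.

\begin{lemma}\label{lem:support}
If $c\in\RM(r,m)$ and $|y+c|\le|y|$, then $c\subseteq U$.
\end{lemma}

\begin{proof}
Let $y'=y+c$ and $X=y'\setminus U$. Since $y\subseteq U$, we also have $X=c\setminus U$. For $f,g\in\cP$ the product $fg$ has degree at most $2s$, so it is orthogonal to $c$. Hence
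\[
B(f,g):=\sum_{\xi\in y}f(\xi)g(\xi)=\sum_{\xi\in y'}f(\xi)g(\xi).
\]
We bound the rank of the bilinear form $B$ on $\cP$ from both sides.

\emph{Lower bound.} By (F3), the functions of degree at most $s$ on $A_v$ restrict onto all of $\F^{H_v}$. Those that vanish on the eight points of $F_v\times\{0\}$ therefore restrict onto a subspace of dimension at least $|H_v|-8$. By Lemma~\ref{lem:inside}, each of them extends to a member of $\cP$ that vanishes on all the other sets $H_u$. Since $|y|\le|H|+2N$, we obtain
\[
\dim\cP|_y\ge\dim\cP|_H\ge|H|-8N\ge|y|-10N .
\]
The rank of $B$ is the rank of the standard inner product of $\F^y$ on the subspace $R=\cP|_y$. Thus
\[
\operatorname{rank}B=\dim R-\dim(R\cap R^\perp)\ge2\dim R-|y|\ge|y|-20N .
\]

\emph{Upper bound.} If $f\in\cP_0$, then $f$ vanishes on $y$, so $B(f,g)=0$ for all $g\in\cP$. By the second expression for $B$, the subspaces $\cP_0|_{y'}$ and $\cP|_{y'}$ of $\F^{y'}$ are orthogonal. Hence
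\[
\operatorname{rank}B\le\dim\cP|_{y'}\le|y'|-\dim\cP_0|_{y'}\le|y|-\dim\cP_0|_X .
\]

The two bounds give $\dim\cP_0|_X\le20N$. If $X$ had a subset of $20N+1$ points, Lemma~\ref{lem:outside} applied to that subset would contradict this. So $|X|\le20N$, and Lemma~\ref{lem:outside} applies to $X$ itself. If $X$ is nonempty, some $f\in\cP_0$ is therefore nonzero at exactly one point of $X$. As $f$ vanishes on $U$, we get $\sum_{\xi\in c}f(\xi)=1$. This is impossible, because $c$ is orthogonal to $\cP$. Hence $X=\emptyset$.
\end{proof}

\begin{lemma}\label{lem:span}
Every $c\in\RM(r,m)$ with $c\subseteq U$ equals $c_\lambda$ for some labeling $\lambda$.
\end{lemma}

\begin{proof}
Let $A_v^*$ be the set of points of $A_v$ with $z\ne0$. All of them are unshared. Take distinct $\xi,\xi'\in A_v^*$. The indicator of $\{\xi,\xi'\}$ has even weight, so by (F2) it has degree at most $2s$ on $A_v$. Lemma~\ref{lem:inside} with $D=2s$ extends it to a polynomial of degree at most $2s$ whose support meets $U$ in exactly $\{\xi,\xi'\}$. This polynomial is orthogonal to $c$, so $c(\xi)=c(\xi')$.

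Let $\lambda(v)$ be the common value of $c$ on $A_v^*$. The codeword $c+c_\lambda$ is supported in $\F^b\times\{0\}$, so its weight is at most $2^b<2^{2s+1}$. By (F1) it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $G$ and $k\le2N$ from Proposition~\ref{prop:signed} and apply the construction. Denote its parameters $m$ and $r$ by $m_1$ and $r_1$. Since $0$ is a codeword, a codeword $c$ nearest to $y$ satisfies $|y+c|\le|y|$. By Lemmas~\ref{lem:support} and~\ref{lem:span} it has the form $c_\lambda$, and so \eqref{eq:cost} gives
\[
\dist_{r_1}(y)=N(2^{2s}-2)+\opt(G).
\]
Thus the formula is satisfiable if and only if $\dist_{r_1}(y)\le\tau_1$, where $\tau_1=N(2^{2s}-2)+k\le N2^{2s}$.

To reach the prescribed order, choose a sufficiently large $m=O(m_1)$ with $m\ge m_1/\epsilon^2$. Both $r(m)$ and $m-r(m)$ are then at least $m_1$. In Proposition~\ref{prop:pad}, apply the second operation $r(m)-r_1$ times and the first operation $m-r(m)-(2s+1)$ times. We get an equivalent instance for $\RM(r(m),m)$, of length $2^m=N^{O(1)}$, with threshold
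\[
\tau=2^{m-r(m)-2s-1}\,\tau_1\le N\delta/2 .
\]
Finally, $\delta^\epsilon\ge2^{\epsilon^2m}\ge2^{m_1}\ge N$, so $\tau\le\delta^{1+\epsilon}$.
\end{proof}

\begin{remark}
We are free to choose $m$ odd in the last step. Hence decoding is NP-complete for the self-dual codes $\RM((m-1)/2,m)$, which have rate exactly $1/2$. Since the code depends only on its length, no preprocessing of it can yield polynomial-size decoding circuits unless $\mathrm{NP}\subseteq\mathrm{P/poly}$.
\end{remark}

\section{Conclusion}

Maximum-likelihood decoding of binary Reed--Muller codes is NP-complete. Under the randomized SH, exhaustive search is moreover essentially optimal for the orders $2\le r=o(m)$. Both are worst-case statements, and they leave room for efficient decoding of random errors up to capacity.

Several questions remain. Is it hard to approximate the distance to $\RM(r,m)$ within a constant factor? Our reductions only create an additive gap. What is the complexity, in terms of the block length, when $m-r$ is a constant larger than $3$? The case $r=m-4$ corresponds to minimizing $T$-count \cite{AM}. It would also be interesting to extend Theorem~\ref{thm:main} to larger fields, and to find analogous results for BCH codes and for full-length Reed--Solomon codes.

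\end{document}
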